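\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,xspace}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\CF}[1]{\textsf{$#1$-Commodity Flow}\xspace}
\newcommand{\Conc}{\textsf{Concurrent Flow}\xspace}
\newcommand{\tO}{\tilde O}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dZ}[1]{\langle #1\rangle}

\title{Conditional Lower Bounds for Exact Multicommodity Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that under the Strong Exponential Time Hypothesis (SETH), deciding
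whether two commodities can be routed fractionally in a \emph{directed} graph
with $m$ edges requires time $m^{2-o(1)}$, even if the graph is sparse and
acyclic and has unit capacities. The same bound holds for three commodities in
a sparse \emph{undirected} graph with unit capacities. With one commodity
fewer, both problems are solvable in time $m^{1+o(1)}$, by the maximum-flow
algorithm of Chen et al.\ [FOCS 2022] and a theorem of Hu [Operations Research
1963]. This settles, under SETH, for which numbers of commodities the exact
problem admits an almost-linear time algorithm. Earlier evidence of hardness,
due to Itai [JACM 1978] and to Ding, Kyng, and Zhang [ICALP 2022], is relative
to general linear programming.

The bound extends to approximation. For every fixed $c\in(0,1]$, computing the
maximum concurrent flow value to $L=m^c$ bits of precision requires time
$(mL)^{1-o(1)}$, although the input and output together have only $\tO(m)$
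bits. All of these results follow already from the hardness of MAX-CNF-SAT,
which is a weaker assumption than SETH.

Finally, we show that deterministic reductions from SETH cannot give larger
exponents, for the exact problem or at any precision, unless the
nondeterministic version of SETH fails.
\end{abstract}

\section{Introduction}

In the multicommodity flow problem, several commodities have to be routed
through a shared network, each from its own source to its own sink. The problem
goes back to the 1950s~\cite{FF58}. It is a basic model of transportation and
communication, and a standard tool in the design of algorithms~\cite{AMO93}.
A \emph{network} consists of a directed or undirected graph $G=(V,E)$ with $n$
nodes and $m$ edges, edge capacities $c_e$, and $k$ commodities
$(s_i,t_i,d_i)$. The capacities and the demands $d_i$ are positive integers
bounded by $\poly(m)$, and $k$ is a constant throughout. A \emph{flow} assigns
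nonnegative real weights to $s_it_i$-paths, for all $i$, so that the paths
through each edge $e$ have total weight at most $c_e$. The \emph{throughput}
$\theta^*$ of the network is the largest $\theta$ for which some flow ships
$\theta d_i$ units of every commodity $i$.

\begin{definition}[\CF{k}]
Given a network with $k$ commodities, decide whether all the demands can be met,
that is, whether $\theta^*\ge1$.
\end{definition}

\begin{definition}[\Conc]
Given a network and an integer $L\ge1$, called the precision, output a number
$\theta$ such that $|\theta-\theta^*|\le 2^{-L}$.
\end{definition}

The case $k=1$ is the maximum flow problem, which Chen, Kyng, Liu, Peng, Probst
Gutenberg, and Sachdeva~\cite{CKL22} solve exactly in time $m^{1+o(1)}$. It is
natural to ask whether this running time can be achieved for two commodities,
or for any constant number of them. We give a negative answer in every case in
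which a positive one is not already known.

\subsection{Prior Work}\label{sec:prior}

\begin{table}[t]
\centering
\begin{tabular}{c c c c c}
\hline\hline
Directed & Commodities & Accuracy & Runtime & Reference\\
\hline
Yes & $1$ & Exact & $m^{1+o(1)}$ & \cite{CKL22}\\
No & $2$ & Exact & $m^{1+o(1)}$ & \cite{Hu63,CKL22}\\
No & $O(1)$ & $1+\varepsilon$ & $\tO(m/\varepsilon)$ & \cite{She17}\\
Yes & $O(1)$ & $1+\varepsilon$ & $m^{1+o(1)}\poly(1/\varepsilon)$
  & \cite{LMP95,CKL22}\\
Yes & $O(1)$ & $1+\varepsilon$
  & $\tO(\sqrt m\,n^{\omega-1/2})\polylog(1/\varepsilon)$ & \cite{BZ23}\\
Yes & $O(1)$ & Exact & Strongly polynomial & \cite{Tar86}\\
\hline\hline
\end{tabular}
\caption{Some algorithms for a constant number of commodities. Here $\omega$ is
the exponent of matrix multiplication, and $\tO$ hides polylogarithmic
factors.}
\label{tab:known}
\end{table}

Table~\ref{tab:known} lists representative algorithms. For two commodities in
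an undirected graph, Hu~\cite{Hu63} proved that the demands can be met if and
only if the capacity of every cut is at least the total demand that it
separates. This can be checked by four maximum-flow computations. For two
commodities in a directed graph, and for three in an undirected one, cuts no
longer determine feasibility, and flows may need arbitrarily large
denominators~\cite{Ita78,Lom85}. Large denominators make a flow expensive to
print, but by themselves they give no lower bound for a problem whose output is
one bit.

The known hardness results are relative to other numerical problems.
Itai~\cite{Ita78} reduced linear programming to directed \CF{2} in polynomial
time, and Ding, Kyng, and Zhang~\cite{DKZ22} gave a nearly-linear time version
of this reduction that tolerates small errors. Related results for systems of
linear equations appear in~\cite{KZ17,BV21}. These reductions leave open the
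possibility that linear programming is itself solvable in almost-linear time.
We know of no published superlinear lower bound under SETH for linear
programming, or for a constant number of commodities.

Such bounds are known when many single-commodity problems have to be solved in
one graph. Abboud, Vassilevska Williams, and Yu~\cite{AVY15} proved an
$n^{2-o(1)}$ bound for the maximum flows from one source to all sinks in a sparse
directed graph, and Krauthgamer and Trabelsi~\cite{KT18} proved an $n^{3-o(1)}$
bound for all pairs. For a single flow computation there is an obstacle. A flow
and a cut certify the answer in near-linear time, and Carmosino et
al.~\cite{CGI16} showed that this precludes a superlinear lower bound by a
deterministic reduction from SETH, unless the nondeterministic version of SETH
(NSETH) is false.

Recall that SETH~\cite{IP01} asserts that for every $\delta>0$ there is a clause
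width for which satisfiability on $N$ variables cannot be decided in time
$O(2^{(1-\delta)N})$. NSETH asserts the same about nondeterministic algorithms
for unsatisfiability. In MAX-CNF-SAT the goal is to find the largest number of
clauses of a CNF formula that can be satisfied together. As
in~\cite{AVY15,KT18}, we assume only that this problem is hard.

\begin{hypothesis}\label{hyp}
For every $\delta>0$ there is a constant $C$ such that MAX-CNF-SAT with $N$
variables and at most $N^C$ clauses has no algorithm running in time
$O(2^{(1-\delta)N})$.
\end{hypothesis}

SETH implies Hypothesis~\ref{hyp}, because a formula of bounded width has
polynomially many distinct clauses. We make no use of the 3SUM and APSP
hypotheses, which were recently refuted~\cite{AV26}.

\subsection{Our Contribution}

We measure time on a word RAM with words of logarithmic length. The lower bounds
apply to randomized algorithms if Hypothesis~\ref{hyp} is assumed for them. All
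the networks that we construct have unit capacities and $m=O(n)$ edges. We write
$[r]$ for $\{1,\dots,r\}$.

\paragraph*{Directed Networks}
Our main result, proved in Section~\ref{sec:directed}, is that a second
commodity raises the complexity from almost linear to at least almost
quadratic.

\begin{theorem}\label{thm:directed}
Under Hypothesis~\ref{hyp}, there is no $\varepsilon>0$ for which \CF{2} in
directed acyclic graphs with unit capacities can be solved in time
$O(m^{2-\varepsilon})$.
\end{theorem}

\paragraph*{Undirected Networks}
In Section~\ref{sec:undirected} we show that in undirected graphs the same jump
occurs at the first case that Hu's theorem does not cover.

\begin{theorem}\label{thm:undirected}
Under Hypothesis~\ref{hyp}, there is no $\varepsilon>0$ for which \CF{3} in
undirected graphs with unit capacities can be solved in time
$O(m^{2-\varepsilon})$.
\end{theorem}

Further commodities can be added on isolated edges. Hence, under the hypothesis,
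\CF{k} is solvable in time $m^{1+o(1)}$ exactly when $k=1$ in directed graphs,
and exactly when $k\le2$ in undirected graphs. Both theorems also apply to
maximizing the total flow of all the commodities: give commodity $i$ a new source,
joined to $s_i$ by $d_i$ paths of length two, and ask whether the maximum is
$\sum_id_i$.

\paragraph*{Generalization to Bounded Precision}
In Section~\ref{sec:precision} we show that the size of the network and the
precision have to multiply in the running time, even though only one number is
requested.

\begin{theorem}\label{thm:precision}
Fix $c\in(0,1]$. Under Hypothesis~\ref{hyp}, there is no $\varepsilon>0$ for
which \Conc with precision $L=\lceil m^c\rceil$ can be solved in time
$O(m^{1+c-\varepsilon})$. This holds for each of the two classes of networks in
Theorems~\ref{thm:directed} and~\ref{thm:undirected}.
\end{theorem}

These bounds depend on high precision. They do not exclude almost-linear time
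when $L=\polylog(m)$, or an almost-linear number of arithmetic operations on
very long numbers, and we do not have matching algorithms. However, they are the
strongest bounds that one can expect from SETH, as we show in
Section~\ref{sec:limits}.

\begin{theorem}\label{thm:limits}
Assume NSETH, and fix $k$ and $\varepsilon>0$. No deterministic reduction from
CNF-SAT shows that SETH would be refuted by an $O(m^{2+\varepsilon})$-time
algorithm for \CF{k}, or by an $O((mL)^{1+\varepsilon})$-time algorithm for \Conc
with $k$ commodities.
\end{theorem}

\paragraph*{Connection to Path Counting and Linear Programming}
The reduction passes through two other problems. We first construct a directed
acyclic graph (DAG) of size about $2^{N/2}$ in which the number $X$ of
$st$-paths has about $2^{N/2}$ bits, and a block of bits in the middle of $X$
counts the satisfying assignments. Linear equations compute $X$ easily. The
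difficulty is that a middle bit of $X$ is far from being a convex function of
$X$. We read it using a convex relaxation of the iterated tent map, and force the
relaxation to be exact by one more inequality, which involves $X^2$. That
inequality is linear as well, because a second copy of the DAG multiplies by $X$
again. The resulting linear program is then written as a flow problem. Along the
way we obtain the following.

\begin{theorem}\label{thm:lp}
Under Hypothesis~\ref{hyp}, neither of the following can be done in time
$O(m^{2-\varepsilon})$ for any $\varepsilon>0$: (a) computing the number of
$st$-paths in a DAG with $m$ edges; (b) deciding the feasibility of a linear
program that has $m$ nonzero entries, all of them integers in $[-4,4]$.
\end{theorem}

Several ingredients are borrowed. Splitting the variables and enumerating
partial assignments is due to Williams~\cite{Wil05}. We use three parts of
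adjustable sizes, with a separate middle subgraph for each assignment to one of
them, as in~\cite{KT18}. We force copies of a vector to agree by Behrend's
convexity argument~\cite{Beh46}, which serves a similar purpose in the lower
bound for Subset Sum in~\cite{ABHS19}. The expansion of $x-x^2$ in iterates of the
tent map is classical, and was applied to neural networks in~\cite{Yar17} and to
mixed-integer programming in~\cite{BHH22}. The two flow gadgets are those of
Even, Itai, and Shamir~\cite{EIS76} and of Vygen~\cite{Vyg95} for integral
flows, and we analyze them for fractional flows with a small error.

\section{Reduction to Path Counting}\label{sec:paths}

In this section we encode satisfiability in the number of paths of a DAG, and
prove Theorem~\ref{thm:lp}(a).

It is convenient to start from an (oblivious) \emph{branching program} $\Pi$ on
$N$ Boolean variables. Such a program has a length $T\ge1$, a set of states $[W]$,
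and a subset of accepting states. It starts in state $1$. In step $r\in[T]$ it
reads the value $\xi$ of a fixed variable $\nu(r)$, and moves from its current
state $\sigma$ to a state $\Pi_r(\sigma,\xi)$. We call $\Pi$ \emph{satisfiable}
if some assignment leads it to an accepting state after step $T$. We always
assume that $T,W\le\poly(N)$ and that $N$ is sufficiently large.

Given a CNF formula and a threshold $p$, a branching program can test whether at
least $p$ clauses are satisfied. It reads the literals clause by clause, and
remembers how many of the earlier clauses are satisfied and whether the current
one is. Trying every $p$ reduces MAX-CNF-SAT with $\poly(N)$ clauses to the
satisfiability of $\poly(N)$ programs. Therefore, to refute
Hypothesis~\ref{hyp} it suffices to decide the satisfiability of branching
programs in time $2^{(1-\delta)N+o(N)}$, for one fixed $\delta>0$.

We write $\dZ{x}$ for the distance from a real number $x$ to the nearest integer.

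\begin{lemma}\label{lem:paths}
Fix $a\in(0,1/2]$. Given a branching program $\Pi$, one can construct in time
$2^{(1-a)N+o(N)}$ a DAG $D$ with nodes $s$ and $t$, and integers $4\le g\le\ell$
with $\ell$ even and $\ell\le2^{aN+o(N)}$, such that the following hold.
\begin{enumerate}
\item[(i)] $D$ has at most $2^\ell$ nodes. Between any two nodes it has at most
two parallel edges and at most $2^\ell$ paths. No edge enters $s$.
\item[(ii)] Let $X$ be the number of $st$-paths. If $\Pi$ is satisfiable then
$\dZ{X/2^{\ell/2}}\ge2^{-g}$, and otherwise $\dZ{X/2^{\ell/2}}\le2^{-g-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=\lfloor\sqrt{aN}\rfloor$, $q=2^d$, and $Q=\{0,\dots,q-1\}$. Partition the
variables into sets $U_1,U_2,U_3$, where each of $U_1$ and $U_2$ consists of $d$
blocks of $d$ variables, and $U_3$ contains the remaining $N-2d^2$ variables. An
assignment to a block is an element of $Q$. We thus regard assignments $\alpha$ to
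$U_1$ and $\beta$ to $U_2$ as vectors in $Q^d$, and we denote assignments to $U_3$
by $\gamma$. For $r\in[T]$, let $i(r)\in[d]$ be the index of the block that
contains $\nu(r)$ if $\nu(r)\in U_1\cup U_2$, and let $i(r)=1$ otherwise.

We first build a DAG $H$ whose paths simulate $\Pi$. A node cannot afford to
store both $\alpha$ and $\beta$. Instead, for each step of $\Pi$, the path guesses
$\beta$ anew, one coordinate at a time, and adds it to a register $w$ that
initially holds $\alpha$. One last guess is subtracted $T$ times. If the register
returns to $\alpha$ and a small checksum $h$ returns to zero, then all the guesses
will turn out to be equal.

Formally, $H$ has a source $s_\alpha$ and a sink $t_\alpha$ for each
$\alpha\in Q^d$. Its inner nodes are all the tuples $(\gamma,\tau,w,h,\sigma)$ with
\[
\tau\in\{0,\dots,(T+1)d\},\quad w\in\{0,\dots,(T+1)q-1\}^d,\quad
h\in\{0,\dots,Tdq^2\},\quad\sigma\in[W].
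\]
Consider an inner node with $\tau=(r-1)d+(i-1)$, where $r\in[T+1]$ and $i\in[d]$.
For each $b\in Q$ it has an edge with \emph{label} $b$ to the tuple
$(\gamma,\tau+1,w',h',\sigma')$ defined next, provided that this tuple is a node.
The vector $w'$ agrees with $w$ outside coordinate $i$.
\begin{itemize}
\item If $r\le T$, then $w'_i=w_i+b$ and $h'=h+b^2$. If $i\ne i(r)$ then
$\sigma'=\sigma$. If $i=i(r)$ then $\sigma'=\Pi_r(\sigma,\xi)$, where $\xi$ is the
value of $\nu(r)$ when block $i$ of $U_1$ is set to $(w_i-(r-1)b)\bmod q$, block
$i$ of $U_2$ is set to $b$, and $U_3$ is set to $\gamma$.
\item If $r=T+1$, then $w'_i=w_i-Tb$, $h'=h-Tb^2$, and $\sigma'=\sigma$.
\end{itemize}
For all $\alpha$ and $\gamma$ we add an edge from $s_\alpha$ to
$(\gamma,0,\alpha,0,1)$, and for each accepting state $\sigma$ an edge from
$(\gamma,(T+1)d,\alpha,0,\sigma)$ to $t_\alpha$.

Since $q^d=2^{d^2}$ and $d^2\ge aN-2\sqrt N$, the number of inner nodes is
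\[
2^{N-2d^2}\cdot((T+1)d+1)\cdot((T+1)q)^d\cdot(Tdq^2+1)\cdot W
\le 2^{(1-a)N+O(\sqrt N\log N)}.
\]
Each of them has at most $q\le2^{\sqrt N}$ outgoing edges, so $H$ can be built
within the claimed time.

\begin{claim}\label{clm:diagonal}
For every $\alpha$, the number of paths from $s_\alpha$ to $t_\alpha$ equals the
number of pairs $(\beta,\gamma)$ such that $\Pi$ accepts $(\alpha,\beta,\gamma)$.
\end{claim}

\begin{proof}[Proof of Claim]
A path from $s_\alpha$ to a sink is determined by $\gamma$ and by its labels, which
we group into vectors $\beta^{1},\dots,\beta^{T},\beta\in Q^d$ according to
$r=1,\dots,T+1$. If the path ends at $t_\alpha$, then $w$ and $h$ end with their
initial values, so
\[
\sum_{r=1}^T\beta^r=T\beta
\qquad\text{and}\qquad
\sum_{r=1}^T\|\beta^r\|_2^2=T\|\beta\|_2^2 .
\]
It follows that
$\sum_r\|\beta^r-\beta\|_2^2=T\|\beta\|_2^2-2T\|\beta\|_2^2+T\|\beta\|_2^2=0$,
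and hence $\beta^r=\beta$ for all $r$.

Conversely, fix $\beta$ and $\gamma$, and follow the labels
$\beta,\beta,\dots,\beta$ from $(\gamma,0,\alpha,0,1)$. The values of $w$ and $h$
stay within their ranges, so all the required edges exist, and the walk ends with
$w=\alpha$ and $h=0$. Just before coordinate $i$ is updated for a given $r\le T$,
we have $w_i=\alpha_i+(r-1)\beta_i$, and the label is $b=\beta_i$. Thus
$w_i-(r-1)b=\alpha_i$, and $\xi$ is the value of $\nu(r)$ under
$(\alpha,\beta,\gamma)$. The entry $\sigma$ therefore follows the computation of
$\Pi$ on this assignment, and the last edge to $t_\alpha$ exists exactly when
$\Pi$ accepts.
\end{proof}

Let $K=2^{d^2}$, number the vectors $\alpha$ by $0,\dots,K-1$, and let $P_{ij}$ be
the number of paths from $s_i$ to $t_j$. By Claim~\ref{clm:diagonal},
$A=\sum_iP_{ii}$ is the number of assignments that $\Pi$ accepts. Set
\[
g=(T+2)N+2,\qquad B=2^g,\qquad \ell=2Kg\le2^{aN+o(N)} .
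\]
The number of ways to choose a source, an assignment $\gamma$, and $(T+1)d$ labels
is at most $2^{(T+2)N}=B/4$. In particular, $\sum_{i,j}P_{ij}\le B/4$.

We obtain $D$ by adding to $H$ two chains of nodes, $u_0,\dots,u_{(K-1)g}$ and
$v_0,\dots,v_{(K-1)g}$, with two parallel edges from each node to the next. We
set $s=u_0$ and $t=v_{(K-1)g}$, and add the edges $(u_{ig},s_i)$ and $(t_i,v_{ig})$
for $0\le i<K$. This adds $O(\ell)$ nodes and edges, which is within the time bound
because $a\le1-a$. A path between two given nodes of $D$ consists of a part in
the first chain, a part in $H$, and a part in the second chain, any of which may
be absent. There are at most $B/4$ choices for the part in $H$, and given it, at
most $B^{K-1}$ for each of the others. The total is at most $B^{2K}=2^\ell$. Since
also $\ell\ge6N$, item~(i) holds.

There are $B^i$ paths from $s$ to $s_i$, and $B^{K-1-j}$ paths from $t_j$ to $t$.
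Therefore
\[
\frac{X}{2^{\ell/2}}=\frac X{B^K}=\sum_{i,j}P_{ij}B^{i-j-1}.
\]
The terms with $i>j$ are integers. The other terms sum to at most
$\sum_{i,j}P_{ij}/B\le1/4$, so their sum equals $\dZ{X/2^{\ell/2}}$. Among them, the
terms with $i=j$ contribute $A/B$, and those with $i<j$ contribute at most
$(B/4)/B^2=2^{-g-2}$. This proves item~(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}(a)]
We may assume that $\varepsilon\le1$. Apply Lemma~\ref{lem:paths} with $a=1/2$, and
compute $X$ in time $2^{(1-\varepsilon/2)N+o(N)}$. By item~(ii), $X$ reveals whether
$\Pi$ is satisfiable, which refutes Hypothesis~\ref{hyp}.
\end{proof}

\section{Reduction to Two-Commodity Flow in Directed Networks}
\label{sec:directed}

Here we prove Theorems~\ref{thm:directed} and~\ref{thm:lp}(b). The main step is to
express the test in Lemma~\ref{lem:paths}(ii) by linear constraints.

A \emph{system} is a set of linear equations and inequalities with integer
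coefficients, over variables in $[0,1]$. Its \emph{size} is the number of variables
plus the sum of the absolute values of all the coefficients and constant terms.
An \emph{$\eta$-solution} gives the variables values in $[0,1]$ that satisfy
every constraint up to an additive error $\eta$. We keep track of errors for use
in Section~\ref{sec:precision}.

\begin{lemma}\label{lem:lp}
Let $\Pi$, $D$, and $\ell$ be as in Lemma~\ref{lem:paths}. One can construct in
near-linear time a system of size $O(|V(D)|+|E(D)|+\ell)$, with entries in
$[-4,4]$, that has a solution if $\Pi$ is satisfiable, and has no
$2^{-10\ell}$-solution otherwise.
\end{lemma}

\begin{proof}
Let $x=X/2^\ell\in[0,1]$. For $z\in[0,1]$, define the tent map
$\Lambda(z)=\min(2z,2-2z)$ and the parabola $\varphi(z)=z-z^2$. Since
$\Lambda(z)=2\dZ{z}$, induction gives $\Lambda^j(z)=2\dZ{2^{j-1}z}$ for $j\ge1$. In
particular, for $J=\ell/2+1\le\ell$,
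\begin{equation}\label{eq:bit}
\Lambda^{J}(x)=2\dZ{X/2^{\ell/2}}.
\end{equation}
We will also use the identity
\begin{equation}\label{eq:tent}
4\varphi(z)=\Lambda(z)+\varphi(\Lambda(z)).
\end{equation}
It is immediate for $z\le1/2$, and both sides are invariant under $z\mapsto1-z$.

The system has variables $p_j,p'_j,z_j,h_j$ for $0\le j\le\ell$, and $y_v,y'_v$ for
the nodes $v$ of $D$, where $z_0$ is another name for $y_t$. In the following
constraints, $j$ ranges over $[\ell]$ and $v$ over the nodes other than $s$, and
the sums are over the edges that enter $v$.
\begin{align}
&p_0=1,\qquad 2p_j=p_{j-1},\qquad y_s=p_\ell,\qquad
  y_v=\textstyle\sum_{(u,v)}y_u, \label{c:first}\\
&p'_0=y_t,\qquad 2p'_j=p'_{j-1},\qquad y'_s=p'_\ell,\qquad
  y'_v=\textstyle\sum_{(u,v)}y'_u, \label{c:second}\\
&z_j\le2z_{j-1},\qquad z_j\le2-2z_{j-1}, \label{c:tent}\\
&h_\ell=0,\qquad 4h_{j-1}=z_j+h_j,\qquad h_0\ge y_t-y'_t, \label{c:tight}\\
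&z_J\ge2p_g. \label{c:test}
\end{align}
The size and the entries are as claimed. Constraints~\eqref{c:first}
and~\eqref{c:second} compute $y_t=x$ and $y'_t=x^2$. Constraints~\eqref{c:tent} say
only that $z_j\le\Lambda(z_{j-1})$, and the role of~\eqref{c:tight} is to force
equality.

Suppose first that $\Pi$ is satisfiable. Let $y_v$ be $2^{-\ell}$ times the number of
$sv$-paths, and set
\[
p_j=2^{-j},\qquad p'_j=xp_j,\qquad y'_v=xy_v,\qquad z_j=\Lambda^j(x),\qquad
h_j=\varphi(z_j).
\]
These values lie in $[0,1]$ by Lemma~\ref{lem:paths}(i), and they satisfy
\eqref{c:first}--\eqref{c:tent}. As $x$ is a multiple of $2^{-\ell}$, each $z_j$ is a
multiple of $2^{j-\ell}$. Hence $z_\ell\in\{0,1\}$ and $h_\ell=0$. The recurrence
in~\eqref{c:tight} is~\eqref{eq:tent}, and $h_0=x-x^2=y_t-y'_t$.
Finally,~\eqref{c:test} follows from~\eqref{eq:bit} and Lemma~\ref{lem:paths}(ii).

For the other direction, fix an $\eta$-solution with $\eta=2^{-10\ell}$.

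\begin{claim}\label{clm:orbit}
Every such solution satisfies $|z_J-\Lambda^J(x)|\le3\cdot4^{-\ell}$.
\end{claim}

\begin{proof}[Proof of Claim]
By induction on $j$, we have $|p_j-2^{-j}|\le\eta$ and $|p'_j-2^{-j}y_t|\le\eta$.
Thus $y_s$ is within $2\eta$ of $2^{-\ell}$, and the equation of every other node
$v$ has error at most $\eta$. An error at $v$ is multiplied in $y_t$ by the number
of $vt$-paths. By Lemma~\ref{lem:paths}(i), and by the same reasoning for $y'$,
\[
|y_t-x|\le\Delta\qquad\text{and}\qquad|y'_t-xy_t|\le\Delta,
\qquad\text{where }\Delta=2\cdot4^\ell\eta .
\]
Consequently $|y'_t-y_t^2|\le2\Delta$, and $y_t-y'_t\ge\varphi(z_0)-2\Delta$.
Unrolling the recurrence in~\eqref{c:tight} gives
$h_0\le\sum_{j=1}^\ell4^{-j}z_j+\eta$. Together with the last constraint
in~\eqref{c:tight}, this yields
\begin{equation}\label{eq:lower}
\sum_{j=1}^\ell4^{-j}z_j\ge\varphi(z_0)-2\Delta-2\eta .
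\end{equation}

We now bound the same sum from above. Let $\rho_j=\Lambda(z_{j-1})-z_j$, which is at
least $-\eta$ by~\eqref{c:tent}. Using~\eqref{eq:tent} and $z+\varphi(z)=2z-z^2$,
\[
4\varphi(z_{j-1})-z_j-\varphi(z_j)
=\rho_j\cdot\bigl(2-\Lambda(z_{j-1})-z_j\bigr)\ge\rho_j^2-3\eta .
\]
Indeed, if $\rho_j\ge0$, then the second factor is at least $\rho_j$, because
$\Lambda(z_{j-1})\le1$. If $\rho_j<0$, then the product is at least $-2\eta$ and
$\rho_j^2\le\eta$. Multiply by $4^{-j}$ and sum over $j\in[\ell]$. The terms
involving $\varphi$ telescope, and $\varphi(z_\ell)\ge0$, so
\[
\varphi(z_0)-\sum_{j=1}^\ell4^{-j}z_j\ge\sum_{j=1}^\ell4^{-j}\rho_j^2-\eta .
\]
Comparing with~\eqref{eq:lower}, we get
$\sum_j4^{-j}\rho_j^2\le2\Delta+3\eta\le9\cdot2^{-8\ell}$, and thus
$|\rho_j|\le3\cdot2^{j-4\ell}$ for every $j$.

The map $\Lambda$ is $2$-Lipschitz, so
$|z_j-\Lambda^j(x)|\le2|z_{j-1}-\Lambda^{j-1}(x)|+|\rho_j|$. Starting from
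$|z_0-x|\le\Delta\le3\cdot2^{-4\ell}$, induction gives
$|z_j-\Lambda^j(x)|\le3(j+1)2^{j-4\ell}$. For $j=J\le\ell$ this is at most
$3\cdot4^{-\ell}$.
\end{proof}

Constraint~\eqref{c:test} and $|p_g-2^{-g}|\le\eta$ give $z_J\ge2^{1-g}-3\eta$. By
Claim~\ref{clm:orbit} and~\eqref{eq:bit},
\[
2\dZ{X/2^{\ell/2}}\ge2^{1-g}-6\cdot4^{-\ell}>2^{-g},
\]
where the last step uses $4\le g\le\ell$. By Lemma~\ref{lem:paths}(ii), $\Pi$ is
satisfiable, which completes the proof of Lemma~\ref{lem:lp}.
\end{proof}

We turn the system into a network using the construction of~\cite{EIS76}, in which
one commodity chooses the values of the variables and the other checks the
constraints.

\begin{lemma}\label{lem:flow}
Given the system of Lemma~\ref{lem:lp}, one can construct in near-linear time a
directed acyclic network with two commodities and unit capacities, whose number
of edges $m=O(n)$ is linear in the size of the system and whose demands are at
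most $m$, with the following properties. If the system has a solution, then
$\theta^*\ge1$. If $\theta^*\ge1-\zeta$ for some $\zeta\in[0,1]$, then the system
has a $\zeta m$-solution.
\end{lemma}

\begin{proof}
For each variable $y$ of the system, call $y$ and $\bar y=1-y$ its
\emph{literals}. Replace every equation by two inequalities, write every
inequality with the variables on the larger side, and replace each term $-cy$
with $c>0$ by $c\bar y-c$. Every constraint now has the form
\[
\sum_{\lambda\in C}\lambda\ge r_C ,
\]
where $C$ is a multiset of literals and $r_C$ is an integer. The amount by which a
point violates a constraint is unchanged. We discard the constraints with
$r_C\le0$, which always hold. At least one remains, namely $p_0\ge1$. The sum of
$|C|+r_C$ over the remaining constraints is linear in the size of the system.

Number the variables $1,\dots,R$, and create nodes $a_0,\dots,a_R$. For each of the
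two literals $\lambda$ of variable $i$, add a directed path $P_\lambda$ from
$a_{i-1}$ to $a_i$. Its internal nodes are one dummy node, followed by two
consecutive nodes $o^-,o^+$ for each occurrence $o$ of $\lambda$ in a constraint.
The first commodity has source $s_1=a_0$, sink $t_1=a_R$, and demand $d_1=1$.

Next add nodes $s_2,t_2$, and a node $C$ for each constraint. For each occurrence
$o$ of a literal in $C$, add the edges $(s_2,o^-)$ and $(o^+,C)$. Join $C$ to $t_2$
by $r_C$ disjoint directed paths of length two. The second commodity has source
$s_2$, sink $t_2$, and demand $d_2=\sum_Cr_C$. All capacities are $1$. The graph is
acyclic and has the claimed size.

Given a solution of the system, ship $1-\lambda$ units of the first commodity along
$P_\lambda$ for each literal $\lambda$. The two paths of each variable carry one
unit in total, so this meets the first demand. For an occurrence $o$ of $\lambda$
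in $C$, the edge $(o^-,o^+)$ has $\lambda$ units of capacity left, and so the path
$s_2\to o^-\to o^+\to C$ can carry up to $\lambda$ units of the second commodity.
These paths are edge-disjoint. Since the constraint holds, we can bring exactly
$r_C$ units to $C$ and forward them to $t_2$.

Conversely, take a flow that ships exactly $(1-\zeta)d_i$ units of each commodity
$i$. The node $t_1$ cannot be reached from any node $C$. Hence every
$s_1t_1$-path follows, for each variable $y$, one of $P_y$ and $P_{\bar y}$ from
start to end. Let $F(\lambda)$ be the amount of the first commodity on $P_\lambda$,
so that $F(y)+F(\bar y)=1-\zeta$. Give $y$ the value $1-F(y)\in[0,1]$. Then
$1-F(\lambda)\le\lambda+\zeta$ for both literals $\lambda$ of $y$.

Every $s_2t_2$-path visits exactly one node $C$, and at most $r_C$ units can leave
$C$. Therefore at least $r_C-\zeta d_2$ units pass through each $C$. A path that
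enters $C$ from $o^+$ uses $(o^-,o^+)$, which is the only edge into $o^+$. It
follows that
\[
r_C-\zeta d_2\le\sum_{\lambda\in C}(1-F(\lambda))
\le\sum_{\lambda\in C}\lambda+\zeta|C| .
\]
Since $d_2$ edges enter $t_2$ and $|C|$ edges enter $C$, we have $d_2+|C|\le m$, and
the values form a $\zeta m$-solution.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:directed} and~\ref{thm:lp}(b)]
We may assume that $\varepsilon\le1$. Apply Lemma~\ref{lem:paths} with $a=1/2$,
followed by Lemmas~\ref{lem:lp} and~\ref{lem:flow}. In time $2^{N/2+o(N)}$ we obtain
a linear program and a network. Each of them is feasible if and only if $\Pi$ is
satisfiable, where for the network we use $\zeta=0$. An $O(m^{2-\varepsilon})$-time
algorithm for either problem would decide this in time
$2^{(1-\varepsilon/2)N+o(N)}$, refuting Hypothesis~\ref{hyp}.
\end{proof}

\section{Reduction to Three-Commodity Flow in Undirected Networks}
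\label{sec:undirected}

We now prove Theorem~\ref{thm:undirected}. Following~\cite{Vyg95}, we add a third
commodity that takes up all the spare capacity, so that no path can afford to
traverse an edge backwards.

\begin{lemma}\label{lem:undirected}
Let $G$ be the network of Lemma~\ref{lem:flow}, with $m$ edges. One can construct in
near-linear time a sparse undirected network $G'$ with three commodities, unit
capacities, and $O(m)$ edges, such that the following hold for some
$\Phi=O(m^2)$. If $\theta^*(G)\ge1$, then $\theta^*(G')\ge1$. If
$\theta^*(G')\ge1-\zeta$ for some $\zeta\in[0,1]$, then
$\theta^*(G)\ge1-\zeta(1+\Phi)$.
\end{lemma}

\begin{proof}
Let $\chi_i(v)$ be $d_i$ if $v=s_i$, $-d_i$ if $v=t_i$, and $0$ otherwise. Define the
excess of a node $v$ of $G$ by
\[
\mathrm{ex}(v)=\mathrm{outdeg}(v)-\mathrm{indeg}(v)-\chi_1(v)-\chi_2(v).
\]
The excesses sum to zero, and their absolute values sum to $O(m)$. Add two nodes
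$s_3$ and $t_3$. If $\mathrm{ex}(v)>0$, add that many disjoint directed paths of
length two from $s_3$ to $v$. If $\mathrm{ex}(v)<0$, add $-\mathrm{ex}(v)$ such
paths from $v$ to $t_3$. Let $d_3$ be the sum of the positive excesses, which is
positive because $\mathrm{ex}(s_1)=1$. The resulting directed graph $G^+$ is
acyclic, and each of its nodes satisfies
\begin{equation}\label{eq:euler}
\mathrm{outdeg}(v)-\mathrm{indeg}(v)=\chi_1(v)+\chi_2(v)+\chi_3(v).
\end{equation}
The network $G'$ is $G^+$ with unit capacities and with the directions ignored.

Suppose that a flow in $G$ meets the first two demands, and let $f(e)$ be its load
on the edge $e$ of $G^+$. By~\eqref{eq:euler}, the nonnegative function $1-f$ has net
outflow $\chi_3(v)$ at every node $v$. As $G^+$ is acyclic, $1-f$ decomposes into
$s_3t_3$-paths of total weight $d_3$. Thus $\theta^*(G')\ge1$.

For the converse, number the nodes of $G^+$ by $\pi(v)=1,2,\dots$ in topological
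order, and give each edge $(u,v)$ the length $\pi(v)-\pi(u)\ge1$. Let $\Phi=O(m^2)$
be the total length of the edges. By~\eqref{eq:euler},
\[
\Phi=\sum_v\pi(v)\bigl(\mathrm{indeg}(v)-\mathrm{outdeg}(v)\bigr)
=\sum_{i=1}^3d_i\bigl(\pi(t_i)-\pi(s_i)\bigr).
\]
The length of an $s_it_i$-path in $G'$ is $\pi(t_i)-\pi(s_i)$ plus twice the length
of the edges that it traverses backwards. Take a flow in $G'$ that ships exactly
$(1-\zeta)d_i$ units of each commodity, and let $Y$ be the total weight of its paths
that traverse some edge backwards. The weighted sum of the path lengths is at least
$(1-\zeta)\Phi+2Y$. It is also at most $\Phi$, because the capacities are $1$.
Hence $Y\le\zeta\Phi$. Delete these paths. The remaining paths of the first two
commodities are directed paths of $G^+$. They lie in $G$, since no edge enters $s_3$
and none leaves $t_3$. For $i=1,2$ they ship at least
$(1-\zeta)d_i-\zeta\Phi\ge(1-\zeta(1+\Phi))d_i$ units.
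\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undirected}]
Apply Lemma~\ref{lem:undirected} to the network in the proof of
Theorem~\ref{thm:directed}. The size grows by a constant factor, and taking
$\zeta=0$ shows that $G'$ is feasible if and only if $G$ is.
\end{proof}

Costs can replace the third commodity. Ignore the directions in $G$ itself, and use
the above lengths as costs. The two demands can be met at total cost at most
$\sum_{i=1}^2d_i(\pi(t_i)-\pi(s_i))$ if and only if they can be met by directed
paths. Hence the $m^{2-o(1)}$ bound also holds for \emph{minimum-cost}
two-commodity flow in undirected graphs.

\section{Generalization to Bounded Precision}\label{sec:precision}

The number of bits needed to tell the two cases of the reduction apart is
governed by $\ell$. Decreasing the parameter $a$ makes $\ell$ smaller and the
network larger, while their product stays at most $2^{N+o(N)}$.

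\begin{proof}[Proof of Theorem~\ref{thm:precision}]
We may assume that $\varepsilon\le c$. Set $a=c/(1+c)\le1/2$, so that
$a/c=1-a=1/(1+c)$. Apply Lemmas~\ref{lem:paths}, \ref{lem:lp}, and~\ref{lem:flow},
and in the undirected case also Lemma~\ref{lem:undirected}. This gives a network with
$m_0\le2^{(1-a)N+o(N)}$ edges. If $\Pi$ is satisfiable, then $\theta^*\ge1$.
Otherwise the system has no $2^{-10\ell}$-solution, and the error bounds in
Lemmas~\ref{lem:flow} and~\ref{lem:undirected} imply that $\theta^*<1-2^{1-L_0}$,
for an integer
\[
L_0=10\ell+O(\log m_0)\le2^{aN+o(N)}
\]
that the reduction can compute. Thus, comparing an estimate of precision
$L\ge L_0$ with $1-2^{-L_0}$ decides whether $\Pi$ is satisfiable.

Add isolated edges until the network has $m=\max(m_0,\lceil L_0^{1/c}\rceil)$
edges. Then $\lceil m^c\rceil\ge L_0$ and $m\le2^{N/(1+c)+o(N)}$. An algorithm with
running time $O(m^{1+c-\varepsilon})$ would therefore decide satisfiability in time
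$2^{(1-\varepsilon/(1+c))N+o(N)}$, refuting Hypothesis~\ref{hyp}.
\end{proof}

\section{Limits of Reductions from SETH}\label{sec:limits}

We prove Theorem~\ref{thm:limits} by the method of~\cite{CGI16}, that is, by
exhibiting short certificates. We use the following form of linear programming
duality~\cite{SM90}. If each $t_i$ is reachable from $s_i$, then $\theta^*$ is the
minimum of $\sum_ec_e\lambda_e$ over all edge lengths $\lambda\ge0$ that satisfy
$\sum_id_i\dist_\lambda(s_i,t_i)\ge1$.

\begin{lemma}\label{lem:nondet}
For fixed $k$, \Conc has a nondeterministic algorithm with running time $\tO(mL)$,
and \CF{k} has one with running time $\tO(m^2)$. That is, on every input some
computation accepts, and every accepting computation outputs a valid answer.
\end{lemma}

\begin{proof}
If some $t_i$ is not reachable from $s_i$, then $\theta^*=0$, so assume otherwise.
Let $U\le\poly(m)$ bound the capacities and demands, and let
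$\mu=2^{-L-\lceil\log_2(2mU)\rceil}$. The algorithm guesses, for every commodity,
its flow on every edge in each permitted direction, and it guesses lengths
$\lambda_e\in[0,1]$. All these numbers are multiples of $\mu$ and are at most $U$,
so they have $O(L+\log m)$ bits. It verifies flow conservation and the capacity
constraints, and it verifies $\sum_id_i\dist_\lambda(s_i,t_i)\ge1$ by Dijkstra's
algorithm. Let $\theta^-$ be the smallest fraction of a demand that the flow ships,
and let $\theta^+=\sum_ec_e\lambda_e$. Then $\theta^-\le\theta^*\le\theta^+$. The
algorithm accepts and outputs $\theta^+$ if $\theta^+-\theta^-\le2^{-L}$. Its running
time is $\tO(mL)$.

To see that some computation accepts, take an optimal flow in which each commodity
uses at most $m$ paths, and round the weight of each path down to a multiple of $\mu$.
This gives $\theta^-\ge\theta^*-m\mu$. Optimal lengths can be truncated at $1$,
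because $d_i\ge1$ for all $i$. Rounding them up gives $\theta^+\le\theta^*+mU\mu$.
Hence $\theta^+-\theta^-\le2mU\mu\le2^{-L}$.

Finally, $\theta^*$ is the optimum of a linear program with $O(m)$ variables and
constraints, whose entries are integers of absolute value at most $U$. By Cramer's
rule and Hadamard's inequality, it is a rational number with denominator
$2^{O(m\log m)}$. Therefore precision $L=O(m\log m)$ suffices to decide whether
$\theta^*\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limits}]
A reduction as in the statement is a deterministic algorithm for CNF-SAT with an
oracle for the flow problem. It is correct for all valid answers of the oracle.
For some fixed $\delta>0$, it runs in time $2^{(1-\delta)N}$ times a polynomial in
the length of the formula, when each call is charged $m^{2+\varepsilon}$ or
$(mL)^{1+\varepsilon}$, respectively. Answer each call by the algorithm of
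Lemma~\ref{lem:nondet}, whose running time is within a constant factor of this
charge. Accept if all the calls accept and the reduction reports that the formula is
unsatisfiable. For every fixed clause width, this is a nondeterministic algorithm
for unsatisfiability with running time $2^{(1-\delta)N}\poly(N)$, contradicting
NSETH.
\end{proof}

\end{document}
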